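\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\fr}{\mathfrak}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rec}{\operatorname{rec}}
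\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\RG}{\mathrm R\Gamma}

\begin{document}

\title[Darmon points and the equivariant BSD conjecture]{Darmon points and the equivariant Birch and Swinnerton-Dyer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and $K$ a real quadratic field. For ring class characters $\chi$ of arbitrary order we prove a Gross--Zagier type formula relating the $p$-adic Darmon point attached to $\chi$ to second derivatives of Mazur--Tate elements of $E$ over $K$. We deduce that Darmon's conjectures, with coefficients in $\bar\Q$, follow from the equivariant Tamagawa number conjecture. More precisely, the equivariant Birch and Swinnerton-Dyer conjecture for $E$ over abelian extensions of $K$ implies that Darmon points are $\bar\Q$-linear combinations of points defined over the predicted ring class fields, and that their heights compute $L'_K(E,\chi,1)$. Its analogue in higher weight then gives the Shimura reciprocity law.
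\end{abstract}

\maketitle

\section{Introduction}

This article has three aims. The first is to prove an exact formula for Darmon points (also called Stark--Heegner points) in terms of the special values of the $L$-function of an elliptic curve over a real quadratic field. The second is to show that, by virtue of this formula, the equivariant Birch and Swinnerton-Dyer conjecture implies that Darmon points are global up to algebraic coefficients and satisfy the analogue of the theorem of Gross and Zagier. The third is to derive their conjectural reciprocity law in the same manner. We begin with the background.

Let $E_{/\Q}$ be an elliptic curve of conductor $N$ and $K$ a real quadratic field of discriminant $d_K$ prime to $N$. Suppose that $N=pDM$ with pairwise coprime factors, where $p\geq5$ is a prime, $D\geq1$ is a square-free product of an even number of primes, and
\begin{equation}\label{heeg}
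\text{the primes dividing $pD$ are inert in $K$ and those dividing $M$ are split in $K$.}
\end{equation}
For $c$ prime to $Nd_K$ let $\cO_c$ be the order of $K$ of conductor $c$, let $H_c$ be its narrow ring class field and let $\rec:\Pic^+(\cO_c)\simeq\Gal(H_c/K)$ be the Artin map. Fix a sign $\epsilon$. To every optimal embedding $\psi$ of $\cO_c$ into an Eichler order of level $M$ in the quaternion algebra of discriminant $D$ one attaches, by $p$-adic integration, a local point $P_\psi\in E(K_p)\otimes\Q$. The construction is due to Darmon (\cite{Dar}) if $D=1$. In general it is due to Greenberg (\cite{Gr}), and was made unconditional in \cite{DG} and \cite{LRV1}. For a character $\chi$ of $\Pic^+(\cO_c)$ set
\[ P_\chi:=\sum_{\fr a\in\Pic^+(\cO_c)}\chi(\fr a)P_{\psi^{\fr a}}. \]
The main conjectures of the theory (\cite[\S5]{Dar}, \cite{Gr}, \cite[Conjecture 3.8]{LRV}) predict that $P_\psi$ is defined over $H_c$, that $P_{\psi^{\fr a}}=\rec(\fr a)^{-1}P_\psi$, and that the height of $P_\chi$ computes $L'_K(E,\chi,1)$.

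For many quadratic characters the point $P_\chi$ can be compared with Heegner points, as was shown by Bertolini and Darmon (\cite{BD}) and then in \cite{LV}, \cite{LMH} and \cite{Mok}. For general $\chi$, Darmon--Rotger and Bertolini--Seveso--Venerucci (\cite{Ast}) proved under suitable hypotheses that one of the two Frobenius eigencomponents of $P_\chi$ comes from a Selmer class. Even if Shafarevich--Tate groups are finite, a Selmer class is only a $p$-adic combination of global points, and a result of this kind leaves open whether the coefficients are algebraic.

Longo, Rotger and Vigni showed in \cite{LRV} that the conjectures on Darmon points imply the rank zero case of the Birch and Swinnerton-Dyer conjecture over $H_c$; the Mordell--Weil part of that conclusion was later obtained unconditionally in \cite{DR}. Here we go in the opposite direction, and derive the conjectures on Darmon points from the standard conjectures on complex $L$-functions. To our knowledge, no such implication was known.

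We now describe the results. Let $q_E$ be the Tate period of $E$ at $p$, let $\fr t$ be the three-dimensional space of continuous homomorphisms $K_p^\times\to\bar\Q_p$ and let $\fr t_0$ be the plane of those that kill $q_E$. By Tate's uniformization, $\fr t_0$ is dual to
\[ \widehat E_p:=\bigl(\varprojlim E(K_p)/p^n\bigr)\otimes_{\Z_p}\bar\Q_p. \]
The localization map $E(H_c)\otimes\bar\Q\to\widehat E_p$ is injective (Lemma \ref{inj}), and we view it as an inclusion.

Let $\chi$ be a ring class character of conductor $c$ and sign $\epsilon$. The field $K$ has only one $\Z_p$-extension. Nevertheless, by allowing ramification at a sequence of auxiliary primes $\ell_n$ we construct in Section \ref{aux-sec} a limit $\Theta_\chi$ of $\chi$-twisted Mazur--Tate elements of $E_{/K}$ which is a power series in three variables, with tangent space $\fr t$. The primes are chosen so that $a_{\ell_n}(E)$ converges $p$-adically to some $a\neq2$. Let $\kappa\in\bar\Q^\times$ be the constant in Waldspurger's formula for geodesic periods (\S\ref{periods}); it does not depend on $K$ or $\chi$. Our Gross--Zagier type formula is unconditional.

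\begin{theorem}\label{thmA}
The series $\Theta_\chi$ vanishes to order at least two at the origin, and for all $\lambda\in\fr t_0$
\[ \kappa\sqrt{d_K}\cdot\tfrac12\partial_\lambda^2\Theta_\chi=-\epsilon(a-2)^2\cdot\lambda(P_\chi)\,\lambda(P_{\chi^{-1}}). \]
\end{theorem}

Whereas the formula of \cite{LRV} computes the image of a Darmon point in a group of connected components, this one determines the logarithms of both Frobenius eigencomponents of $P_\chi$ up to sign.

For the arithmetic consequences we assume the $p$-part of the equivariant Birch and Swinnerton-Dyer conjecture for $E$ over abelian extensions of $K$. This is a case of the equivariant Tamagawa number conjecture of Kato and Burns--Flach (\cite{Ka}, \cite{BF}), and is recalled as Conjecture \ref{bsd}. It involves neither Darmon points nor $p$-adic $L$-functions. Write $\Omega^\pm$ for the real and imaginary periods of $E$ and $\langle\,,\rangle$ for the bilinear N\'eron--Tate pairing relative to $K$.

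\begin{theorem}\label{thmB}
Assume Conjecture \ref{bsd}. Then every Darmon point $P_\psi$ of conductor $c$ belongs to $E(H_c)\otimes\bar\Q$. If $\chi$ has conductor $c$ and sign $\epsilon$ then
\[ \langle P_\chi,P_{\chi^{-1}}\rangle=\pm\frac{\kappa\,c\sqrt{d_K}}{\ord_p(q_E)}\cdot\frac{L'_K(E,\chi,1)}{(\Omega^\epsilon)^2}, \]
and $P_\chi\neq0$ if and only if $L'_K(E,\chi,1)\neq0$.
\end{theorem}

Let $f_k$ be the newform of weight $k$ in the Hida family of $E$.

\begin{theorem}\label{thmC}
Assume in addition the equivariant Tamagawa number conjecture for $f_k$ (Conjecture \ref{tnc}) for a sequence of weights $k>2$ tending $p$-adically to $2$. Then
\[ P_{\psi^{\fr a}}=\rec(\fr a)^{-1}(P_\psi)\qquad\text{for all $\fr a\in\Pic^+(\cO_c)$.} \]
\end{theorem}

These results fall short of Darmon's conjectures in two respects. Theorems \ref{thmB} and \ref{thmC} are conditional, and they give coefficients in $\bar\Q$ rather than in $\Q$. The second defect comes from one square root for each character (Remark \ref{sqrt}).

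The proofs rest on two observations. Once tame ramification is allowed, the derivative in the weight direction, which is known to see Darmon points, can be exchanged for a derivative along twists of $E$ itself. Moreover, the Tamagawa number conjecture controls Mazur--Tate elements up to a local factor at $p$, and this factor can be eliminated by comparing $\chi$ with a character of rank zero. In particular, no local $\varepsilon$-constant conjecture is needed.

Several ideas are borrowed. The use of auxiliary primes to see all of $K_p^\times$ in a global Galois group comes from the work of Dasgupta and Kakde on Brumer--Stark units (\cite{DK}), and the limit process is that of Taylor and Wiles. The exchange of derivatives is a second order variant of the method of Greenberg and Stevens (\cite{GS}). Darmon points appear as derivatives of toric periods in \cite{BD} and \cite{LV} for the weight direction, and in \cite{BG} and \cite{FG} for the anticyclotomic direction. The deduction of $p$-adic leading terms from zeta elements by means of Bockstein maps follows \cite{Nek} and \cite{BKS}.

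\vskip 2mm
\noindent\emph{Notation and conventions.} We view $\bar\Q$ inside $\C$ and fix an isomorphism $\C\simeq\bar\Q_p$. We also fix a Frobenius element $\varphi\in\Gal(\bar\Q_p/\Q_p)$. The Artin map sends uniformizers to arithmetic Frobenius elements, and we use it to identify Galois characters with characters of ideles or ideals. A bar denotes the non-trivial automorphism of $K$ or $K_p$ and the maps it induces, $\Nm$ is the norm, and $\langle\,\cdot\,\rangle:\Z_p^\times\to1+p\Z_p$ is the projection.

The signature of a finite order character $\xi$ of $K$ is the pair $(s_1,s_2)$ of its values at $-1$ at the real places, and $\Omega_\xi:=\Omega^{s_1}\Omega^{s_2}$. If $\xi$ is a ring class character, that is, trivial on $\A_\Q^\times$, then $s_1=s_2$ is its \emph{sign}. We let $\cO$ be the ring of integers of a large enough finite extension of $\Q_p$.

\section{Darmon points and Hida families}

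\subsection{Darmon points}\label{dp}

Let $\log_E$ be the branch of the logarithm with $\log_E(q_E)=0$. A basis of $\fr t_0$ is given by
\[ \lambda^\pm(x):=\tfrac12(\log_Ex\pm\log_E\bar x), \]
and $\fr t=\fr t_0\oplus\bar\Q_p\ord_p$. Conjugation on $K_p^\times/q_E^\Z$ induces a linear involution $P\mapsto\bar P$ of $\widehat E_p$, equal to $a_p(E)\varphi$, and $\lambda^\pm(\bar P)=\pm\lambda^\pm(P)$. Since $p\cO_K$ splits completely in $H_c$, we have $H_c\subset K_p$.

\begin{lemma}\label{inj}
The map $E(H_c)\otimes\bar\Q\to\widehat E_p$ is injective.
\end{lemma}

\begin{proof}
Suppose that the logarithms of $Q_1,\dots,Q_r\in E(H_c)$ satisfy a non-trivial linear relation over $\bar\Q$. By the $p$-adic analytic subgroup theorem (\cite[Theorem 2.2]{FP}), the point $(Q_1,\dots,Q_r)$ lies in a proper algebraic subgroup of $E^r$. The curve $E$ has no complex multiplication, because it has multiplicative reduction at $p$. Hence the $Q_i$ are dependent over $\Z$.
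\end{proof}

Let $B$ be the indefinite quaternion algebra of discriminant $D$ and let $R\supset R'$ be Eichler orders of levels $M$ and $Mp$. Write $\Gamma_0^D(M)$, $\Gamma_0^D(Mp)$ and $\Gamma$ for the groups of elements of norm one in $R$, $R'$ and $R[1/p]$. Identify $R\otimes\Z_p$ with $\mathrm M_2(\Z_p)$ so that $R'$ is upper triangular modulo $p$.

The curve $E$ determines, up to a rational multiple, a non-torsion class in the first cohomology group of $\Gamma$ with values in the $\Z$-valued measures of total mass zero on $\PP^1(\Q_p)$. It has the Hecke eigenvalues of $E$, and the involution $W_\infty$ acts on it by $\epsilon$. Fix a cocycle $\mu$ in this class. For $\lambda\in\fr t_0$ and $\tau\in K_p-\Q_p$ there is a function $\beta=\beta_{\lambda,\tau}:\Gamma\to\bar\Q_p$ with
\begin{equation}\label{beta}
\beta(\gamma_1\gamma_2)-\beta(\gamma_1)-\beta(\gamma_2)=\int_{\PP^1(\Q_p)}\lambda\Bigl(\frac{x-\gamma_1^{-1}\tau}{x-\tau}\Bigr)d\mu_{\gamma_2}(x)
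\end{equation}
(\cite{Dar}, \cite{DG}, \cite{LRV1}). It is unique because $\Gamma^{\rm ab}$ is finite (\cite[Proposition 2.1]{LRV}).

Let $\psi$ be an optimal embedding of $\cO_c$ into $R$, with $(c,N)=1$. Let $\varepsilon_c>1$ generate the totally positive units of $\cO_c$, set $\gamma_\psi:=\psi(\varepsilon_c)$, and define $\tau_\psi$ by $\psi(x)\binom{\tau_\psi}1=x\binom{\tau_\psi}1$ for $x\in K$. As in \cite[\S3.2]{LRV}, the \emph{Darmon point} $P_\psi\in\widehat E_p$ is given by
\[ \lambda(P_\psi)=\beta_{\lambda,\tau_\psi}(\gamma_\psi)\qquad(\lambda\in\fr t_0). \]
If $\fr a$ is an invertible ideal of $\cO_c$, write $R\psi(\fr a)=Rb_{\fr a}$ with $b_{\fr a}$ of positive norm and set $\psi^{\fr a}:=b_{\fr a}\psi b_{\fr a}^{-1}$. The following formal properties are well known (cf. \cite[\S5]{Dar}).

\begin{lemma}\label{formal}
Let $\chi$ be a character of $\Pic^+(\cO_c)$.
\begin{enumerate}
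\item If $\chi$ has sign $-\epsilon$ then $P_\chi=0$.
\item There is a root of unity $\zeta$ such that $\bar P_\chi=\zeta P_{\chi^{-1}}$.
\item Let $\ell\nmid Nc$ split in $K$, with $\chi$ trivial on both primes above $\ell$. For a suitable optimal embedding $\psi'$ of $\cO_{c\ell}$ one has $\sum_{\fr a\in\Pic^+(\cO_{c\ell})}\chi(\fr a)P_{\psi'^{\fr a}}=(a_\ell(E)-2)P_\chi$.
\item If $\chi$ has conductor $c'\,|\,c$ then $P_\chi$ is an algebraic multiple of the corresponding point of level $c'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The involution $W_\infty$ acts on embeddings as the class of $(\sqrt{d_K})$ (\cite[Proposition 4.2]{LRV}), which gives (1). Next, $\bar P_\psi=-P_{\bar\psi}$ by \eqref{beta}, and conjugation inverts the action of $\Pic^+(\cO_c)$. The embedding $\bar\psi$ has the opposite orientation to $\psi$ at each prime dividing $DM$, so its class is the image of some $\psi^{\fr b}$ under the Atkin--Lehner involution $W_{DM}$. This involution acts on the class of $\mu$ by a sign, whence (2).

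For (3) apply $T_\ell$ to $\psi$. Two of the $\ell+1$ neighbours of $\psi$ are its translates by the primes above $\ell$. The $\gamma_\psi$-orbits of the others are permuted simply transitively by the kernel of $\Pic^+(\cO_{c\ell})\to\Pic^+(\cO_c)$. Part (4) follows in the same way from the Hecke operators at the primes dividing $c/c'$.
\end{proof}

\subsection{The Hida family}

Let $\I:=\Z_p[[X]]$, viewed as a ring of functions of the weight $k=2+p^eX$. The integer $e$ will be enlarged finitely many times. Let $\W$ be the set of integers $k\geq2$ with $k\equiv2\pmod{4(p-1)p^{e+1}}$. Hida theory gives ordinary newforms $f_k$ of trivial character for $k\in\W$, where $f_2$ is attached to $E$ and $f_k$ has level $DM$ for $k>2$. The Hecke eigenvalues of their ordinary stabilizations are interpolated by elements of $\I$. Let $\alpha\in\I^\times$ be the eigenvalue of $U_p$, and define $\delta:K_p^\times\to\I^\times$ by
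\[ \delta(p)=\alpha^2,\qquad\delta(x)=\langle\Nm x\rangle^{(k-2)/2}\quad\text{for units $x$}. \]
The formula of Greenberg and Stevens for the $\mathcal L$-invariant (\cite{GS}) says that
\begin{equation}\label{gs}
\delta\equiv1+(k-2)\lambda^+\pmod{(k-2)^2}.
\end{equation}
For $e$ large, the self-dual twist of Hida's Galois representation has a free $\I$-lattice $\mathbf T$ with an exact sequence of $G_{K_p}$-modules
\begin{equation}\label{fil}
0\longrightarrow\I(\delta^{-1})(1)\longrightarrow\mathbf T\longrightarrow\I(\delta)\longrightarrow0
\end{equation}
and with specialization $T_pE$ at $k=2$. Write $T_k$ for its specialization at $k\in\W$ and $V_k:=T_k\otimes\bar\Q_p$.

\subsection{Darmon points as derivatives}

Let $\DD$ be the $\I$-dual of the module of continuous functions $F:\Q_p^2-\{0\}\to\I$ such that $F(xv)=\delta(x)F(v)$ for $x\in\Q_p^\times$. The group $\mathrm{GL}_2(\Q_p)$ acts on $\DD$ through its action on column vectors. At $k=2$ the module $\DD$ specializes to the measures on $\PP^1(\Q_p)$. As a $\Gamma_0^D(Mp)$-module it is the sum $\DD_\infty\oplus\DD_0$ of the parts supported on the lines through $\Z_p^\times\times p\Z_p$ and through $\Z_p\times\Z_p^\times$. The next statement is a version of a result of \cite{GR} (see also \cite{BD}, \cite{DG}).

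\begin{proposition}\label{Phi}
There is a cocycle $\Phi\in Z^1(\Gamma,\DD)[1/p]$ specializing to $\mu$ at $k=2$, whose component $\Phi_\infty\in H^1(\Gamma_0^D(Mp),\DD_\infty)[1/p]$ is an eigenclass of sign $\epsilon$ for the Hida family.
\end{proposition}

\begin{proof}
The control theorem (\cite{GS} if $D=1$, \cite{DG} if $D>1$) lifts the corresponding component of $\mu$ to an eigenclass $\Phi_\infty$. By Shapiro's lemma, $\Phi_\infty$ comes from a class on $\Gamma_0^D(M)$ with values in $\DD$. Write the restriction of this class to $\Gamma_0^D(Mp)$ as $\Phi_\infty+\Phi_0$.

Let $W\in R'$ be an element of norm $p$ normalizing $R'$. Then $W\Phi_0=U_p\Phi_\infty=\alpha\Phi_\infty$, and $W^2$ acts as $\delta(p)=\alpha^2$. So $\alpha^{-1}W$ fixes $\Phi_\infty+\Phi_0$. As $\Gamma$ is the amalgam of $\Gamma_0^D(M)$ and its $W$-conjugate along $\Gamma_0^D(Mp)$, our class and its transform by $\alpha^{-1}W$ glue to a class on $\Gamma$. In weight two it agrees with $\mu$ on both factors. It therefore agrees with $\mu$ on $\Gamma$, since no non-zero bounded measure is invariant under $\Gamma_0^D(Mp)$. Adding a coboundary gives equality of cocycles.
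\end{proof}

\begin{proposition}\label{der}
Let $\lambda=u\lambda^++t\lambda^-$. View $\bar\Q_p[z]/(z^2)$ as an $\I$-algebra via $k\mapsto2+uz$, and let $F_\tau(x,y):=1+z\lambda(x-\tau y)$. Then $\Phi_{\gamma_\psi}(F_{\tau_\psi})=z\lambda(P_\psi)$.
\end{proposition}

\begin{proof}
By \eqref{gs}, the function $F_\tau$ has the required homogeneity. Since $\mu_\gamma$ has total mass zero, $\Phi_\gamma(F_\tau)=z\beta(\gamma)$ for some $\beta:\Gamma\to\bar\Q_p$. The function $F_\tau\circ\gamma_1$ is the product of $F_{\gamma_1^{-1}\tau}$ and a constant congruent to $1$ modulo $z$. Hence the cocycle relation gives
\[ z\bigl(\beta(\gamma_1\gamma_2)-\beta(\gamma_1)-\beta(\gamma_2)\bigr)=\Phi_{\gamma_2}\bigl(F_{\gamma_1^{-1}\tau}-F_\tau\bigr), \]
which is \eqref{beta}.
\end{proof}

\section{Special values and a theorem of Waldspurger}

In this section $K$ is any real quadratic field satisfying \eqref{heeg}. Set $\rho_k:=\alpha(k)^2p^{2-k}$.

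\subsection{Mazur--Tate elements}

Let $\mathbf e$ be the standard additive character of $\A_K/K$. The Gauss sum of a finite order character $\xi$ of conductor $\fr f_\xi$ is
\[ \fr g(\xi):=\prod_{v\nmid\infty}\ \sum_{x\in(\cO_{K,v}/\fr f_\xi)^\times}\xi_v(x/y_v)\,\mathbf e_v(x/y_v), \]
where $y_v$ generates $\fr f_\xi\sqrt{d_K}$ at $v$. If $\xi$ and $\eta$ have coprime conductors then
\begin{equation}\label{gauss}
\fr g(\xi\eta)=\xi(\fr f_\eta)^{-1}\eta(\fr f_\xi)^{-1}\fr g(\xi)\fr g(\eta).
\end{equation}
If $\xi$ is a ring class character of conductor $c$ and sign $\epsilon$ then $\fr g(\xi)=\epsilon c$, by the theorem of Fr\"ohlich and Queyrut (\cite{FQ}).

By \eqref{heeg}, the root number of $E_{/K}$ is $-1$, and so is that of its twist by any ring class character unramified at $N$. For $k>2$ the root number of $f_k$ over $K$ is $+1$. Thus, for $k>2$ and $\xi$ unramified at $DM$ of signature $(\epsilon,\epsilon)$, the functional equation reads
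\begin{equation}\label{fe}
\fr g(\xi)L_K(f_k,\xi,k/2)=\xi(DM\cO_K)\,\fr g(\xi^{-1})L_K(f_k,\xi^{-1},k/2).
\end{equation}
Write $G(\fr m)$ for the narrow ray class group of modulus $\fr m$, and $[x]$ for the class of $x\in K_p^\times$.

\begin{proposition}\label{MT}
Fix a signature. There are an integer $n_0$, non-zero constants $v_k$ for $k\in\W$, and elements $\Theta_{\fr f}\in p^{-n_0}\cO[[X]][[G(\fr fp^\infty)]]$ for all ideals $\fr f$ prime to $N$, with the following properties. Here $\xi$ has the given signature and $v_2=\Omega_\xi^{-1}$.
\begin{enumerate}
\item If $\xi$ has conductor $\fr fp^m$ with $m\geq1$ then $\Theta_{\fr f}(k,\xi)=v_k\,\rho_k^{-m}\,\fr g(\xi)L_K(f_k,\xi,k/2)$.
\item Modulo the relations $[x]=\delta(x)^{-1}$ for units $x\in K_p^\times$, one has
\[ \Theta_{\fr f}=\bigl(1-\delta(p)^{-1}[p]^{-1}\bigr)\theta_{\fr f} \]
with $p^{n_0}\theta_{\fr f}$ integral.
\item If $\fr f=\ell\fr f_\xi$, where $\ell$ is a split prime and $\xi$ is trivial at both primes above $\ell$, then $\theta_{\fr f}(2,\xi)=(a_\ell(E)-2)^2\,\fr g(\xi)L_K(E,\xi,1)/\Omega_\xi$.
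\end{enumerate}
\end{proposition}

\begin{proof}
For $\fr f=1$ these are the $p$-adic $L$-function and the improved $p$-adic $L$-function of the base change of our family to $K$, centred at $s=k/2$ and scaled by a constant (\cite[Part 1]{BDJ}; see also \cite{BH}). We explain how the tame level is inserted, the point being that $n_0$ does not depend on $\fr f$.

The construction starts from an eigenclass $\Psi$ of the given signature in the compactly supported, distribution-valued $H^2$ of the Hilbert modular surface. A fixed multiple of $\Psi$ is integral. The measure is obtained by evaluating $\alpha^{-2m}\Psi$ on the automorphic cycles of level $p^m$, and it is bounded because $\alpha$ is a unit. The factorization in (2) is the $U_p$-relation between the total masses at levels $p$ and $1$.

For general $\fr f$, apply the same evaluations to the translate of $\Psi$ by $\prod_{v^n\|\fr f}\bigl(\begin{smallmatrix}1&\varpi_v^{-n}\\0&1\end{smallmatrix}\bigr)$. This translate is a $U_p$-eigenclass with the same denominator as $\Psi$, and it is fixed by $\bigl(\begin{smallmatrix}x&0\\0&1\end{smallmatrix}\bigr)$ for units $x\equiv1\pmod{\fr f}$. We obtain a measure on $G(\fr fp^\infty)$ with the same bound, satisfying (2).

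The values of this measure are Hecke integrals, in which only the factors at $v^n\|\fr f$ have changed. With $\mathrm W_v$ the spherical Whittaker function and $1+\varpi_v^n\cO_{K,v}$ of volume one, such a factor is
\[ \int_{K_v^\times}\mathrm W_v\bigl(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\bigr)\mathbf e_v(y\varpi_v^{-n})\xi_v(y)\,d^\times y. \]
If $\xi_v$ has conductor $v^n$, this is $\xi_v(\varpi_v^n)$ times the local Gauss sum. In the situation of (3) it is $-1+(\ell-1)(L_v-1)=(a_\ell(E)-2)L_v$, where $L_v$ is the local $L$-factor at $s=1$. Dividing the measure by the group element $\prod_v\varpi_v^n$ gives (1) and (3).
\end{proof}

\subsection{Geodesic periods}

Let $\psi$ be an optimal embedding of $\cO_c$ with $(c,N)=1$, and put $\nu(x,y):=x-\tau_\psi y$. Then $\nu$ maps $\Z_p^2$ isomorphically onto the integers of $K_p$, and $\nu\circ\psi(x)=\bar x\nu$. For an ideal $\fr a$ prime to $pc$ let $\nu_{\fr a}:=\nu\circ b_{\fr a}^{-1}$; it is a unit multiple of $x-\tau_{\psi^{\fr a}}y$. Let $d_{\fr a}\in\Z_p^\times$ be the discriminant of the quadratic form $\Nm\circ\nu_{\fr a}$. For a ring class character $\xi$ of conductor dividing $cp^\infty$ define
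\begin{equation}\label{toric}
\cP(k,\xi):=\sum_{\fr a\in\Pic^+(\cO_c)}\xi(\fr a)\,\langle d_{\fr a}\rangle^{(2-k)/4}\,\Phi_{\gamma_{\psi^{\fr a}}}\bigl((\delta\xi_p)\circ\nu_{\fr a}\bigr).
\end{equation}
The function $(\delta\xi_p)\circ\nu_{\fr a}$ is invariant under $\gamma_{\psi^{\fr a}}$, because $\xi_p(\varepsilon_c)=1$. Replacing $\fr a$ by $x\fr a$, with $x$ totally positive, multiplies the three factors of a term by $\xi_p(x)^{-1}$, $\delta(x)$ and $\delta(x)^{-1}\xi_p(x)$. Hence the sum is well defined.

\begin{proposition}\label{wald}
There are constants $w_k$ for $k\in\W$, independent of $K$, with $w_2\neq0$ and such that
\[ \cP(k,\xi)\,\cP(k,\xi^{-1})=w_k\,\rho_k^{-m}\,cp^m\sqrt{d_K}\,L_K(f_k,\xi,k/2) \]
whenever $\xi$ has sign $\epsilon$ and conductor $cp^m$ with $m\geq1$.
\end{proposition}

\begin{proof}
Let $I_k(\xi)$ be the $\xi$-weighted sum, over $\Pic^+(\cO_{cp^m})$, of the periods of the quaternionic cohomology class of sign $\epsilon$ of $f_k$ along the closed geodesics of conductor $cp^m$. Each period is taken against the $(k-2)/2$-th power of the invariant quadratic form of discriminant one. The explicit form of Waldspurger's theorem (\cite{Wa}, \cite[Theorem 1.8]{CST}; cf. \cite{Po}) states that
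\[ I_k(\xi)I_k(\xi^{-1})=w'_k\,cp^m\sqrt{d_K}\,L_K(f_k,\xi,k/2), \]
with $w'_k\neq0$ independent of $K$ and $\xi$.

Now split each term of \eqref{toric} along the fibres of $\PP^1(\Q_p)\to\PP^1(\Z/p^m\Z)$. The pairs formed by a class $\fr a$ and a $\gamma_{\psi^{\fr a}}$-orbit of fibres are indexed by $\Pic^+(\cO_{cp^m})$. Each fibre is the image of the support of $\DD_\infty$ under a matrix of determinant $p^{m-1}$. It corresponds to an edge of the Bruhat--Tits tree joining vertices of conductors $cp^{m-1}$ and $cp^m$, which for $k=2$ is the test vector prescribed in \cite{CST}.

The relation $U_p\Phi_\infty=\alpha\Phi_\infty$ contributes $\alpha(k)^{1-m}$, and normalizing the discriminant contributes $p^{(m-1)(k-2)/2}$. For $k>2$ the ordinary stabilization of $f_k$ has two terms, one for each end of the edge. The term of conductor $cp^{m-1}$ is killed by summing against $\xi$. Thus $\cP(k,\xi)$ is $\bigl(p^{(k-2)/2}/\alpha(k)\bigr)^mI_k(\xi)$ times a constant that depends only on $\Phi$ and $k$, and is non-zero for $k=2$.
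\end{proof}

\subsection{Comparison of periods}\label{periods}

Let $v_k$ be the constants of Proposition \ref{MT} for the signature $(\epsilon,\epsilon)$, and set $\kappa:=w_2/v_2=w_2(\Omega^\epsilon)^2$.

\begin{proposition}\label{kappa}
The number $\kappa$ lies in $\bar\Q^\times$. There is an analytic function $\kappa(k)$ on a neighbourhood of $2$ which equals $w_k/v_k$ at all $k\in\W$ in that neighbourhood, including $k=2$.
\end{proposition}

\begin{proof}
We first find a non-zero geodesic period, for a possibly different field. The map $\phi(\gamma):=\mu_\gamma(\Z_p)$ is a non-zero homomorphism $\Gamma_0^D(Mp)\to\Z$. Consider the following conditions on $\gamma$: for $r|pD$ the algebra $\Q_r[\gamma]$ is an unramified quadratic field, and for $r|M$ its intersection with $R\otimes\Z_r$ is isomorphic to $\Z_r^2$. These are non-empty open conditions, so by strong approximation they hold on a coset of a subgroup of finite index. The map $\phi$ does not vanish identically on such a coset. Choose $\gamma$ in it with $\phi(\gamma)\neq0$.

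Since $\gamma$ has infinite order, $K':=\Q(\gamma)$ is a real quadratic field, and it satisfies \eqref{heeg}. By Fourier inversion on $\Pic^+(K'\cap R')$, some ring class character $\xi'$ of $K'$, of sign $\epsilon$ and unramified at $DM$, has a non-zero toric period. Hence $L_{K'}(E,\xi',1)\neq0$ by \cite{Wa}, and the root number forces $\xi'$ to be ramified at $p$.

Let $\Theta'$ and $v'_k$ be given by Proposition \ref{MT} for $K'$. Then
\[ \cP(k,\xi')\cP(k,\xi'^{-1})=\epsilon\sqrt{d_{K'}}\,(w_k/v'_k)\,\Theta'(k,\xi'), \]
and $\Theta'(2,\xi')\neq0$. So $w_k/v'_k$ is analytic near $2$.

By \cite{Ro} there is a Dirichlet character $\omega$ of sign $\epsilon$, ramified at $p$ and unramified at $DMd_Kd_{K'}$, such that $L_K(E,\omega\circ\Nm,1)$ and $L_{K'}(E,\omega\circ\Nm,1)$ are non-zero. For every $k$ these $L$-functions factor as products of two Dirichlet twists of sign $\epsilon$. Let $v^\circ_k$ be the interpolation constants of the two-variable $p$-adic $L$-function over $\Q$ (\cite{GS}). Dividing $\Theta(k,\omega\circ\Nm)$ by the product of the two corresponding $p$-adic $L$-functions shows that $v_k/(v_k^\circ)^2$ is analytic and non-zero near $2$. The same holds for $v'_k/(v^\circ_k)^2$, and the second assertion follows.

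Finally, $\cP(2,\xi'^{\pm1})$ is algebraic. So is $\Theta'(2,\xi')$, because $L_{K'}(E,\xi',1)/L_{K'}(E,\omega\circ\Nm,1)$ is algebraic by \cite{Sh}. Thus $\kappa\in\bar\Q^\times$.
\end{proof}

\section{Auxiliary primes}\label{aux-sec}

From now on $\chi$ is a ring class character of $K$ of sign $\epsilon$ and conductor $c$ prime to $Nd_K$.

\subsection{Choice of the primes}

A quadratic character of $K$ which has signature $(+,-)$ and is trivial at all primes dividing $N$ changes the root number of $E_{/K}$ to $+1$. By \cite[Theorem B]{FH} we may fix such a character $\chi_0$ with
\[ L_K(E,\chi_0,1)\neq0. \]
Both $\chi$ and $\chi_0$ are trivial on $K_p^\times$. Let $S$ consist of the archimedean places of $K$ and those dividing $Nc\,\fr f_{\chi_0}$. Put $\varepsilon:=\varepsilon_1$.

\begin{lemma}\label{primes}
There are $a\in\Z_p-\{2\}$ and primes $\ell_n$, lying below no place of $S$, such that
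\begin{enumerate}
\item $\ell_n\equiv1\pmod{p^n}$, $\ell_n$ splits in $K$, and $\chi$, $\chi_0$ are trivial at the primes above $\ell_n$;
\item neither $p$ nor $\varepsilon$ is a $p$-th power modulo these primes;
\item $a_{\ell_n}(E)\to a$ in $\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The extensions $K(p^{1/p})$ and $K(\varepsilon^{1/p})$ of $K$ are not Galois. A group is not the union of two proper subgroups, so the elements of $\Gal(\bar\Q/K^{\rm ab})$ that move both $p^{1/p}$ and $\varepsilon^{1/p}$ form a non-empty open set. By Serre's open image theorem, its image in $\mathrm{SL}(T_pE)$ is open. It therefore contains an element $\sigma$ of trace $a\neq2$. By the Chebotarev density theorem, choose primes whose Frobenius elements approximate $\sigma$.
\end{proof}

Let $\Delta\simeq\Z_p^3$ be the pro-$p$ completion of $K_p^\times$ and $\Delta^-\simeq\Z_p$ its largest quotient on which conjugation acts by inversion. Let $\Delta_n$ and $\Delta_n^-$ be their quotients by $p^n$-th powers, and let $h$ be the class number of $K$.

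\begin{lemma}\label{eta}
There is a homomorphism $\eta_n:\A_K^\times/K^\times\to\Delta_n$ which commutes with conjugation, is unramified outside $p\ell_n$, and has local component $x\mapsto x^h$ at $p$.
\end{lemma}

\begin{proof}
Let $U$ be the group of ideles that are units at all finite places other than $p$, so that $U\cap K^\times=\cO_K[1/p]^\times$. The map
\[ \cO_K[1/p]^\times\otimes\Z/p^n\Z\longrightarrow(\cO_K/\ell_n)^\times\otimes\Z/p^n\Z \]
is an isomorphism, since $p$ and $\varepsilon$ generate the two eigenspaces of conjugation on both sides. Hence the projection $K_p^\times\to\Delta_n$ extends uniquely to a homomorphism $\eta^0_n:UK^\times/K^\times\to\Delta_n$ that is trivial on the units outside $p\ell_n$. By uniqueness it commutes with conjugation. As $UK^\times$ has index $h$, we can set $\eta_n(x):=\eta_n^0(x^h)$.
\end{proof}

We regard characters of $\Delta_n$ as characters of $K$ by means of $\eta_n$. They are trivial at infinity, and those of $\Delta_n^-$ are ring class characters. Call such a character \emph{primitive} if it is ramified at all three primes dividing $p\ell_n$.

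\subsection{Passage to the limit}

Set
\[ \Lambda:=\cO[[\Delta]],\qquad\cR:=\Lambda[[X]],\qquad\cR_n:=\cO[\Delta_n][[X]], \]
and define $\cR^-$ and $\cR_n^-$ in the same way using $\Delta^-$. Fix a non-principal ultrafilter on the positive integers. Given $F_n\in\cR_n[1/p]$ with bounded denominators, lift them to $\cR[1/p]$ with the same bound and take the limit along the ultrafilter. The limit exists because $\cR$ is compact, and it does not depend on the lifts. This operation respects sums and products.

\begin{lemma}\label{limit}
Let $F=\lim F_n$ and $k\in\W$. If $F_n(k,\eta)=0$ for all $n$ and all primitive characters $\eta$ of $\Delta_n$, then $F(k,\cdot)=0$. The same holds for $\Delta^-$.
\end{lemma}

\begin{proof}
For $v|p\ell_n$ let $g_{v,n}$ be the value of $\eta_n$ at the idele equal to $\varepsilon$ at $v$ and to $1$ elsewhere. Then $F_n(k,\cdot)\prod_v(g_{v,n}-1)=0$. The product of the three elements $g_{v,n}$ is $1$, the one at $p$ is $\varepsilon^h$, and the other two agree in $\Delta_n^-$. So all three have non-trivial limits in $\Delta^-$. The lemma follows because $\cO[[\Delta]]$ and $\cO[[\Delta^-]]$ are domains.
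\end{proof}

The \emph{origin} is the point $k=2$, $\eta=1$. For $F\in\cR[1/p]$ define homogeneous polynomials $F^{(i)}$ on $\bar\Q_p\oplus\fr t$ by
\[ F\bigl(2+uz,\exp(z\lambda/h)\bigr)=\sum_{i\geq0}F^{(i)}(u,\lambda)z^i. \]
The factor $1/h$ makes $\lambda$ the derivative of the local component at $p$.

For $\xi\in\{\chi,\chi_0\}$ let $\Theta_{\xi,n}\in\cR_n[1/p]$ be the image of $\Theta_{\ell_n\fr f_\xi}$ under $g\mapsto\xi(g)\eta_n(g)$, and set
\[ \Theta_\xi:=\lim\Theta_{\xi,n}\in\cR[1/p]. \]
The series of the introduction is the restriction of $\Theta_\chi$ to $k=2$, and $\frac12\partial_\lambda^2\Theta_\chi$ means $\Theta_\chi^{(2)}(0,\lambda)$. Parts (2) and (3) of Proposition \ref{MT} give
\begin{equation}\label{theta0}
\Theta_{\chi_0}^{(0)}=0,\qquad\Theta_{\chi_0}^{(1)}(0,\ord_p)=(a-2)^2\,\fr g(\chi_0)L_K(E,\chi_0,1)/\Omega_{\chi_0}\neq0.
\end{equation}

\section{Gross--Zagier type formula and Darmon points}

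No conjecture is assumed in this section.

\subsection{The self-dual directions}

\begin{proposition}\label{selfdual}
The image of $\Theta_\chi$ in $\cR^-[1/p]$ vanishes to order at least two at the origin, and
\[ \epsilon\kappa\sqrt{d_K}\,\Theta_\chi^{(2)}(u,t\lambda^-)=(a-2)^2\,(u\lambda^++t\lambda^-)(P_\chi)\cdot(u\lambda^+-t\lambda^-)(P_{\chi^{-1}}). \]
\end{proposition}

\begin{proof}
Write down \eqref{toric} for the embedding of conductor $c\ell_n$ in Lemma \ref{formal}(3). Replace $\xi_p$ by the character $x\mapsto x^h$ with values in $\Delta^-\subset\cR^-$, and replace $\xi(\fr a)$ by $\chi(\fr a)$ times a lift of $\eta_n(\fr a)$ to $\Delta^-$. We obtain $\cP_{\chi,n}\in\cR^-[1/p]$, with denominator bounded by that of $\Phi$, such that $\cP_{\chi,n}(k,\eta)=\cP(k,\chi\eta)$ for characters $\eta$ of $\Delta_n^-$.

By Proposition \ref{der}, the term of index $\fr a$ vanishes at the origin and has linear part $\chi(\fr a)(u\lambda^++t\lambda^-)(P_{\psi'^{\fr a}})$. Therefore $\cP_\chi:=\lim\cP_{\chi,n}$ vanishes at the origin, and by Lemma \ref{formal}(3)
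\[ \cP_\chi^{(1)}(u,t\lambda^-)=(a-2)(u\lambda^++t\lambda^-)(P_\chi). \]
The same holds for $\chi^{-1}$.

Enlarge $e$ so that $\kappa(k)\in\cO[[X]][1/p]$. For $k\in\W$ and primitive $\eta$, Propositions \ref{MT}, \ref{wald} and \ref{kappa} give
\[ \cP_{\chi,n}(k,\eta)\,\cP_{\chi^{-1},n}(k,\eta^{-1})=\epsilon\sqrt{d_K}\,\kappa(k)\,\Theta_{\chi,n}(k,\eta). \]
By Lemma \ref{limit} and the Zariski density of $\W$, the limits satisfy the same identity in $\cR^-[1/p]$. Now compare the terms of degree at most two.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Gauss sums and $L$-values are unchanged when a character is composed with conjugation, which takes $\chi^{-1}$ to $\chi$. Hence \eqref{fe}, Proposition \ref{MT}(1) and Lemma \ref{limit} yield
\[ \Theta_\chi(k,\eta)=\eta(g)\,\Theta_\chi(k,\bar\eta^{-1}),\qquad g:=\lim\eta_n(DM\cO_K). \]
On tangent vectors the involution $\eta\mapsto\bar\eta^{-1}$ fixes $u$ and $\lambda^-$ and changes the signs of $\lambda^+$ and $\ord_p$. Combined with Proposition \ref{selfdual}, this shows that $\Theta_\chi^{(0)}=\Theta_\chi^{(1)}=0$. It then shows that $\Theta_\chi^{(2)}$ is invariant under the involution, so that
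\begin{equation}\label{even}
\Theta_\chi^{(2)}(u,s\lambda^++t\lambda^-)=\Theta_\chi^{(2)}(u,t\lambda^-)+s^2\,\Theta_\chi^{(2)}(0,\lambda^+).
\end{equation}

For $k\in\W$ close to $2$, let $\eta:\Delta\to1+p\Z_p$ be the character whose $h$-th power is the specialization of $\delta^{-1}$ at $k$. Modulo $p^n$ it factors through $\Delta_n$, and the resulting character of $K$ has local component $\delta^{-1}$ at $p$. By Proposition \ref{MT}(2), the element $p^{n_0}\Theta_{\chi,n}$ vanishes at $(k,\eta)$ modulo $p^n$. Hence $\Theta_\chi(k,\eta)=0$.

By \eqref{gs} these points approach the origin in the direction $(1,-\lambda^+)$. So $\Theta_\chi^{(2)}(1,-\lambda^+)=0$, and \eqref{even} gives
\[ \Theta_\chi^{(2)}(0,\lambda^+)=-\Theta_\chi^{(2)}(1,0). \]
For $\lambda=s\lambda^++t\lambda^-$ we now obtain from \eqref{even} and Proposition \ref{selfdual}
\[ \epsilon\kappa\sqrt{d_K}\,\Theta^{(2)}_\chi(0,\lambda)=-(a-2)^2\bigl(s^2\lambda^+(P_\chi)\lambda^+(P_{\chi^{-1}})+t^2\lambda^-(P_\chi)\lambda^-(P_{\chi^{-1}})\bigr). \]
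The last bracket equals $\lambda(P_\chi)\lambda(P_{\chi^{-1}})$, because the mixed terms of this product cancel by Lemma \ref{formal}(2). \qed

\section{Tamagawa numbers and Selmer complexes}

\subsection{The conjectures}

Let $L/K$ be a finite abelian extension with group $G$. Let $\Sigma$ be a finite set of places of $K$ containing the archimedean ones, those dividing $N$ and those ramified in $L$, and let $G_\Sigma$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$. With $G_\Sigma$ acting on $\Z_p[G]$ by multiplication, the complex $\RG(G_\Sigma,T_k\otimes\Z_p[G])$ is perfect. Its specialization at a character $\xi$ of $G$ is $\RG(G_\Sigma,V_k\otimes\xi)$.

Put $H^1_s(\xi):=H^1(K_p,V_k\otimes\xi)/H^1_f(K_p,V_k\otimes\xi)$. The dual exponential, together with the N\'eron differential (if $k=2$) or the form $f_k$ (if $k>2$), identifies $H^1_s(\xi)$ with $(\bar\Q_p\otimes_{\Q_p}\xi)^{G_{K_p}}$. The map $x\otimes y\mapsto(xy,\varphi(x)y)$ identifies the latter with $\bar\Q_p^2$. We obtain an isomorphism
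\[ \vol:\textstyle\bigwedge^2H^1_s(\xi)\simeq\bar\Q_p \]
which depends only on $k$ and the local character $\xi_p$. The local cohomology of $V_k\otimes\xi$ vanishes at finite places not above $p$, so Poitou--Tate duality gives an exact sequence
\begin{equation}\label{PT}
\begin{split}
0\to H^1_f(K,V_k\otimes\xi)\to H^1(G_\Sigma,V_k\otimes\xi)&\to H^1_s(\xi)\\
&\to H^1_f(K,V_k\otimes\xi^{-1})^\vee\to H^2(G_\Sigma,V_k\otimes\xi)\to0.
\end{split}
\end{equation}
Together with $\vol$, it induces
\[ \vartheta_\xi:{\det}^{-1}\RG(G_\Sigma,V_k\otimes\xi)\simeq\det H^1_f(K,V_k\otimes\xi)\otimes\det H^1_f(K,V_k\otimes\xi^{-1}). \]

Let $E(L)^\xi\subset E(L)\otimes\bar\Q$ be the subspace on which $G$ acts by $\xi$. The Kummer map sends $E(L)^{\xi^{-1}}$ into $H^1_f(K,V_2\otimes\xi)$. Write $L_\Sigma$ for the $L$-function over $K$ without the Euler factors in $\Sigma$, and $L^*_\Sigma$ for its leading coefficient.

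\begin{conjecture}\label{bsd}
For all $L$ and $\Sigma$ as above the following hold.
\begin{enumerate}
\item The $p$-primary part of the Shafarevich--Tate group of $E_{/L}$ is finite, and for all $\xi$ one has $\ord_{s=1}L_K(E,\xi,s)=\dim E(L)^\xi$.
\item For bases $(Q_i)$ of $E(L)^{\xi^{-1}}$ and $(Q'_i)$ of $E(L)^\xi$, the number
\[ \mathcal L_\Sigma(\xi):=L_\Sigma^*(E,\xi,1)\big/\bigl(\Omega_\xi\det\langle Q_i,Q'_j\rangle\bigr) \]
is algebraic.
\item The $\Z_p[G]$-module $\det^{-1}\RG(G_\Sigma,T_2\otimes\Z_p[G])$ has a basis $\mathbf z$ such that, for all $\xi$,
\[ \vartheta_\xi(\mathbf z)=\mathcal L_\Sigma(\xi)\cdot\textstyle\bigwedge_iQ_i\otimes\bigwedge_iQ'_i. \]
\end{enumerate}
\end{conjecture}

This is the $p$-part of \cite[Conjecture 4]{BF} for $h^1(E_{/L})(1)$ with coefficients in $\Z[G]$, written in the style of \cite{Ka} and \cite{BKS} and with a weakened rationality statement. No Gauss sum appears because the embeddings $1$ and $\varphi$ used in $\vol$ lie above the two real places of $K$, so that the same resolvent occurs in the complex period. Other conventions for determinants change (3) by signs at the characters of positive rank, which do not affect our arguments.

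In higher weight we need only the following part of the same conjecture, for the central twist of the motive of $f_k$.

\begin{conjecture}\label{tnc}
Let $k\in\W$ with $k>2$. There are periods $\Omega_{k,\xi}\neq0$, depending only on $k$ and the signature of $\xi$, such that the following hold for all $L$ and $\Sigma$.
\begin{enumerate}
\item $H^1_f(K,V_k\otimes\xi)=0$ if and only if $L_K(f_k,\xi,k/2)\neq0$.
\item The module $\det^{-1}\RG(G_\Sigma,T_k\otimes\Z_p[G])$ has a basis $\mathbf z$ with $\vartheta_\xi(\mathbf z)=L_\Sigma(f_k,\xi,k/2)/\Omega_{k,\xi}$ whenever this number is non-zero.
\end{enumerate}
\end{conjecture}

We put $\Omega_{2,\xi}:=\Omega_\xi$. \emph{Conjecture \ref{bsd} is assumed in the rest of the article.}

\subsection{A limit of Selmer complexes}\label{selmer}

Let $\xi\in\{\chi,\chi_0\}$, and let $S_n$ be the union of $S$ and the primes above $\ell_n$. Twist \eqref{fil} by the character $x\mapsto x^h$ of $K_p^\times$ with values in $\Delta\subset\cR^\times$. Let $C^+$ and $C^-$ be the $G_{K_p}$-cohomology complexes of the resulting submodule and quotient. They are perfect over $\cR$ and depend neither on $n$ nor on $\xi$. Fix a basis $\mathbf b$ of $\det^{-1}C^-$.

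Following \cite{Nek}, define the Selmer complex
\[ C_n:=\mathrm{Cone}\bigl(\RG(G_{S_n},\mathbf T\otimes_\I\cR_n(\xi\eta_n))\longrightarrow C^-\otimes_\cR\cR_n\bigr)[-1]. \]
It comes with maps
\[ C^-[-1]\otimes\cR_n\xrightarrow{\ i\ }C_n\xrightarrow{\ j\ }C^+\otimes\cR_n \]
whose composite is, up to sign, the connecting map of \eqref{fil}.

The residual representation of the submodule in \eqref{fil} is $\mu_p$, and that of the quotient is trivial. Since $\mu_p(K_p)=1$, the reduction of $C_n$ modulo the maximal ideal has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero, as the global and the local one are both $-2$. Its cohomology has dimension bounded independently of $n$, because $S_n-S$ has two elements. Therefore
\[ C_n\simeq\bigl[\cR_n^d\xrightarrow{\ A_n\ }\cR_n^d\bigr] \]
in degrees $1$ and $2$, with $d$ independent of $n$.

Apply Conjecture \ref{bsd} to the field cut out by $\xi$ and $\eta_n$, and change coefficients by $g\mapsto\xi(g)\eta_n(g)$. This gives a basis $\mathbf z_n\otimes\mathbf b^{-1}$ of $\det^{-1}C_n$ at $k=2$. After scaling one basis vector of $\cR_n^d$ by a unit, we may assume that it is the standard basis. Set
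\[ A:=\lim A_n,\qquad C:=\bigl[\cR^d\xrightarrow{\ A\ }\cR^d\bigr],\qquad Z_{\xi,n}:=\det A_n,\qquad Z_\xi:=\det A=\lim Z_{\xi,n}. \]

Let $C_\circ$ be the analogous Selmer complex over $\cO$ for $T_2\otimes\xi$ and the set $S$. Let $\mathbf z_\circ\in\det^{-1}\RG(G_S,V_2\otimes\xi)$ be the element prescribed by Conjecture \ref{bsd}(3).

\begin{lemma}\label{patch}
There are maps $C^-[-1]\xrightarrow{i}C\xrightarrow{j}C^+$ and a quasi-isomorphism, compatible with $i$ and $j$, from $C_\circ[1/p]$ to the fibre of $C[1/p]$ at the origin. Under it the standard basis of $\det^{-1}C$ corresponds to $(a-2)^2\,\mathbf z_\circ\otimes\mathbf b^{-1}$.
\end{lemma}

\begin{proof}
Inflation gives a map $\iota_n$ from $C_\circ$ to the fibre of $C_n$ at the origin, compatible with $i$ and $j$ up to homotopy. Its cone is a shift of the cohomology of $T_2(-1)\otimes\cO$ over the residue fields of the two primes above $\ell_n$. So the cohomology of the cone is killed by
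\[ e_n:=\bigl(1-a_{\ell_n}(E)\ell_n^{-1}+\ell_n^{-1}\bigr)^2, \]
and $e_n\to(a-2)^2\neq0$. Hence, for large $n$, a fixed power of $p$ is null-homotopic on the cone.

Fix bounded complexes of finite free modules representing $C^\pm$ and $C_\circ$. Then $i$, $j$, $\iota_n$ and all the homotopies just mentioned are given by matrices of fixed size, and the identities between them pass to the limit. This proves the first assertion. Since $\mathcal L_{S_n}(\xi)=e_n\mathcal L_S(\xi)$, the standard basis of $\det^{-1}C_n$ corresponds under $\iota_n$ to $e_n\mathbf z_\circ\otimes\mathbf b^{-1}$. The determinant of a quasi-isomorphism depends continuously on the matrices involved, which gives the second assertion.
\end{proof}

\subsection{Leading terms}

Let $r:=\ord_{s=1}L_K(E,\chi,s)$, which is odd. If $r=1$, choose a generator $Q'$ of $E(H_c)^\chi$ and put $Q:=a_p(E)\varphi(Q')$. Then $Q$ generates $E(H_c)^{\chi^{-1}}$, and $Q=\bar Q'$ in $\widehat E_p$. We compute $\mathcal L_S(\chi)$ with these bases.

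\begin{proposition}\label{lead}
There is a constant $b\neq0$ such that the following hold.
\begin{enumerate}
\item $Z_{\chi_0}^{(0)}=0$ and $Z_{\chi_0}^{(1)}(u,\lambda)=\pm b\,\mathcal L_S(\chi_0)\,\lambda(q_E)$.
\item $Z_\chi$ vanishes to order at least $r+1$ at the origin.
\item If $r=1$ and $\lambda\in\fr t_0$ then
\[ Z_\chi^{(2)}(u,\lambda)=\pm b\,\mathcal L_S(\chi)\,(\lambda+u\lambda^+)(Q')\cdot(\lambda-u\lambda^+)(Q). \]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H^1$ and $H^2$ be the cohomology groups of $C$ at the origin, with coefficients in $\bar\Q_p$, and let $m$ be their common dimension. Then $\det A$ vanishes to order at least $m$. Its term of degree $m$ is, up to sign, the determinant of the Bockstein map $\partial:H^1\to H^2$ induced by the derivative of $A$ along $(u,\lambda)$. This determinant is taken with respect to the basis of $\det H^1\otimes\det^{-1}H^2$ described in Lemma \ref{patch}.

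Bockstein maps commute with $i$ and $j$ up to sign. On $C^-$ and $C^+$ they are the cup products with $\lambda+u\lambda^+$ and $\lambda-u\lambda^+$ respectively, by \eqref{gs}.

At the origin we have $H^0(C^-)=\bar\Q_p$, $H^1(C^-)=\fr t$, $H^2(C^-)=0$, $H^1(C^+)=\fr t^\vee$ and $H^2(C^+)=\bar\Q_p$. The extension class of \eqref{fil} is $q_E$, so $ji(y)=\pm y(q_E)$ for $y\in\fr t$. The map $H^1(K_p,V_2)\to\fr t$ thus has image $\fr t_0$, and its kernel is $H^1_f$. This identifies $H^1_s(\xi)$ with $\fr t_0$, and the local Tate pairing with evaluation on $\widehat E_p$ up to sign. The definition of the Selmer complex now gives exact sequences
\begin{gather*}
0\longrightarrow\bar\Q_p\,i(1)\longrightarrow H^1\longrightarrow H^1_f(K,V_2\otimes\xi)\longrightarrow0,\\
H^1(G_S,V_2\otimes\xi)\longrightarrow\fr t\xrightarrow{\ i\ }H^2\longrightarrow H^2(G_S,V_2\otimes\xi)\longrightarrow0.
\end{gather*}
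The first one proves (2).

Let $y_1,y_2$ be a basis of $\fr t_0$ with $\vol(y_1\wedge y_2)=1$, and let $y_0\in\fr t$ satisfy $y_0(q_E)=1$. At the origin write $\mathbf b=b_0\,y_1\wedge y_2\wedge y_0$. The number $b_0$ depends neither on these choices nor on $\xi$. Set $b:=(a-2)^2/b_0$.

Let $\xi=\chi_0$. By \eqref{PT}, the group $H^2(G_S,V_2\otimes\xi)$ vanishes and $H^1(G_S,V_2\otimes\xi)\simeq\fr t_0$. Under this isomorphism $\mathbf z_\circ=\mathcal L_S(\chi_0)\,y_1\wedge y_2$. So the standard basis is $\pm b\,\mathcal L_S(\chi_0)\,i(1)\otimes i(y_0)^{-1}$. Since
\[ \partial\,i(1)=\pm i(\lambda+u\lambda^+)=\pm\lambda(q_E)\,i(y_0), \]
we obtain (1).

Let $\xi=\chi$ and $r=1$. By Lemma \ref{inj} the point $Q'$ is non-zero in $\widehat E_p$, so we may assume that $y_1(Q')=0$ and $y_2(Q')=1$. By \eqref{PT}, the group $H^2(G_S,V_2\otimes\chi)$ vanishes, and $H^1(G_S,V_2\otimes\chi)$ has a basis formed by $Q$ and a lift $\tilde y_1$ of $y_1$. Moreover $\mathbf z_\circ=\pm\mathcal L_S(\chi)\,Q\wedge\tilde y_1$. If $\tilde Q\in H^1$ lifts $Q$, the standard basis is therefore
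\[ \pm b\,\mathcal L_S(\chi)\,\bigl(i(1)\wedge\tilde Q\bigr)\otimes\bigl(i(y_2)\wedge i(y_0)\bigr)^{-1}. \]
For $\lambda\in\fr t_0$ we have $\partial\,i(1)=\pm(\lambda+u\lambda^+)(Q')\,i(y_2)$, so the matrix of $\partial$ is triangular. The coefficient of $i(y_0)$ in $\partial\tilde Q$ is
\[ \pm j(\partial\tilde Q)=\pm(\lambda-u\lambda^+)(j\tilde Q)=\pm(\lambda-u\lambda^+)(Q). \]
This proves (3).
\end{proof}

\section{Arithmetic results and consequences}

\subsection{Elimination of the local factor}

For $\xi\in\{\chi,\chi_0\}$ and $v\in S$ finite and prime to $p\fr f_\xi$, the inverse Euler factor at $v$ of $L_K(f_k,\xi\eta,k/2)$ is the value at $(k,\eta)$ of an element of $\cR_n$. Let $Y_{\xi,n}$ be the product of these elements and of $\eta_n(\fr f_\xi)$, and let $Y_\xi:=\lim Y_{\xi,n}$. Then $Y_\xi^{(0)}\neq0$ and
\begin{equation}\label{euler}
L^*_S(E,\xi,1)=(1-p^{-2})\,Y_\xi^{(0)}\,L_K^*(E,\xi,1).
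\end{equation}

\begin{proposition}\label{compare}
At $k=2$ one has
\[ \fr g(\chi_0)\,Y_\chi\Theta_\chi Z_{\chi_0}=\pm\fr g(\chi)\,Y_{\chi_0}\Theta_{\chi_0}Z_\chi. \]
At a weight $k>2$ for which Conjecture \ref{tnc} holds, the two sides agree up to an element of $\bar\Q_p^\times\cdot\Lambda^\times$.
\end{proposition}

\begin{proof}
Let $\eta$ be a primitive character of $\Delta_n$, of conductor $\ell_np^m$. By Proposition \ref{MT}(1), \eqref{gauss} and Lemma \ref{primes}(1),
\begin{equation}\label{an}
(Y_{\xi,n}\Theta_{\xi,n})(k,\eta)=v_k\,\fr g(\xi)\cdot\rho_k^{-m}\fr g(\eta)\cdot L_{S_n}(f_k,\xi\eta,k/2),
\end{equation}
where $v_k$ is taken for the signature of $\xi$.

Since $\eta$ is ramified at $p$, the complexes $C^\pm$ at $(k,\eta)$ have cohomology only in degree one, and their $H^1$ are $H^1_f(K_p,V_k\otimes\eta)$ and $H^1_s(\eta)$ respectively. So the kernel of $A_n(k,\eta)$ is $H^1_f(K,V_k\otimes\xi\eta)$. If the $L$-value in \eqref{an} vanishes, this kernel is non-zero and $Z_{\xi,n}(k,\eta)=0$. Otherwise $C_n$ is acyclic at $(k,\eta)$, and its trivialization is given by the determinant of the isomorphism $H^1(G_{S_n},V_k\otimes\xi\eta)\simeq H^1_s(\eta)$. In both cases
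\begin{equation}\label{alg}
Z_{\xi,n}(k,\eta)=U_{\xi,n}(\eta)\,\Omega_{k,\xi}^{-1}\cdot\vol(\mathbf b(k,\eta))^{-1}\cdot L_{S_n}(f_k,\xi\eta,k/2).
\end{equation}
Here $U_{\xi,n}\in\cO[\Delta_n]^\times$ compares the standard basis with the one provided by the conjecture in weight $k$. By our normalization it is $\pm1$ if $k=2$.

The middle factors in \eqref{an} and \eqref{alg} do not depend on $\xi$. Multiply \eqref{an} for $\chi$ by \eqref{alg} for $\chi_0$, and compare with the product in which $\chi$ and $\chi_0$ are exchanged. The two products differ only by the units $U_{\xi,n}$ and the constants $v_k\Omega_{k,\xi}\,\fr g(\xi)$, which equal $\fr g(\xi)$ when $k=2$. A limit of units is a unit, so Lemma \ref{limit} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

We work at $k=2$ and omit $u=0$ from the notation. By Theorem \ref{thmA}, \eqref{theta0} and Proposition \ref{lead}, the terms of degree three in Proposition \ref{compare} are
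\begin{equation}\label{cubic}
\fr g(\chi_0)\,Y_\chi^{(0)}\,\Theta_\chi^{(2)}Z_{\chi_0}^{(1)}=\pm\fr g(\chi)\,Y_{\chi_0}^{(0)}\,\Theta_{\chi_0}^{(1)}Z_\chi^{(2)}.
\end{equation}
This is an identity of polynomials on $\fr t$, in which $Z_{\chi_0}^{(1)}$ is a non-zero multiple of $\lambda(q_E)$. Note also that, by Lemma \ref{formal}(2),
\begin{equation}\label{squares}
\lambda^\pm(P_\chi)\,\lambda^\pm(P_{\chi^{-1}})=\pm\zeta^{-1}\lambda^\pm(P_\chi)^2.
\end{equation}

Suppose that $r\geq3$. Then $Z_\chi^{(2)}=0$, so $\Theta_\chi^{(2)}=0$. Theorem \ref{thmA} and \eqref{squares} give $\lambda^\pm(P_\chi)=0$, that is, $P_\chi=0$.

Suppose that $r=1$. By Proposition \ref{lead}(3) and Lemma \ref{inj}, the form $Z_\chi^{(2)}$ is not identically zero on $\fr t_0$. So \eqref{cubic} forces $\Theta_{\chi_0}^{(1)}$ to be a multiple of $\lambda(q_E)$, and \eqref{theta0} determines the multiple:
\[ \Theta_{\chi_0}^{(1)}(\lambda)=(a-2)^2\,\fr g(\chi_0)\,\frac{L_K(E,\chi_0,1)}{\Omega_{\chi_0}}\cdot\frac{\lambda(q_E)}{\ord_p(q_E)}. \]
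Cancel $\lambda(q_E)$ in \eqref{cubic}, restrict to $\fr t_0$, and use Proposition \ref{lead} and \eqref{euler}. The constant $b$, the Euler factors and all the terms involving $\chi_0$ disappear. Since $\fr g(\chi)=\epsilon c$, what remains is
\[ \Theta_\chi^{(2)}(\lambda)=\pm(a-2)^2\,\frac{c\,L'_K(E,\chi,1)}{\ord_p(q_E)\,\Omega_\chi\langle Q,Q'\rangle}\,\lambda(Q)\lambda(Q')\qquad(\lambda\in\fr t_0). \]
Comparing with Theorem \ref{thmA}, we find
\[ \lambda(P_\chi)\lambda(P_{\chi^{-1}})=\mathcal A\cdot\lambda(Q)\lambda(Q'),\qquad\mathcal A:=\pm\frac{\kappa\,c\sqrt{d_K}\,L'_K(E,\chi,1)}{\ord_p(q_E)\,\Omega_\chi\langle Q,Q'\rangle}, \]
with a sign independent of $\lambda$. The number $\mathcal A$ lies in $\bar\Q^\times$, by Proposition \ref{kappa} and Conjecture \ref{bsd}(2).

Take $\lambda=\lambda^\pm$ and use \eqref{squares} together with $Q=\bar Q'$. This gives $\lambda^\pm(P_\chi)^2=\zeta\mathcal A\,\lambda^\pm(Q')^2$. Hence there is $x\in\bar\Q^\times$ with $x^2=\zeta\mathcal A$ such that
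\begin{equation}\label{alternative}
P_\chi=xQ'\qquad\text{or}\qquad P_\chi=xQ.
\end{equation}
In both cases $P_\chi$ is a non-zero element of $E(H_c)\otimes\bar\Q$. As $P_{\chi^{-1}}=\zeta^{-1}\bar P_\chi$, we also get
\[ \langle P_\chi,P_{\chi^{-1}}\rangle=\zeta^{-1}x^2\langle Q,Q'\rangle=\mathcal A\,\langle Q,Q'\rangle, \]
which is the height formula.

Finally, parts (1) and (4) of Lemma \ref{formal} show that $P_\chi\in E(H_c)\otimes\bar\Q$ for every character $\chi$ of $\Pic^+(\cO_c)$, whatever its sign and conductor. The point $P_\psi$ is the average of these points. \qed

\subsection{Proof of Theorem \ref{thmC}}

By Fourier inversion and Lemma \ref{formal}, it suffices to show that $P_\chi\in E(H_c)^\chi$ when $\chi$ has conductor $c$ and sign $\epsilon$. We may assume that $r=1$, and must decide between the two possibilities in \eqref{alternative}.

Put $F:=Y_\chi\Theta_\chi Z_{\chi_0}$ and $F_0:=Y_{\chi_0}\Theta_{\chi_0}Z_\chi$. As series in four variables, both vanish to order exactly three at the origin. Let $k_i=2+z_i$ be the given weights, so that $z_i\to0$. By Proposition \ref{compare},
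\[ F(k_i,\cdot)=c_i\,U_i\,F_0(k_i,\cdot) \]
with $c_i\in\bar\Q_p^\times$, $U_i\in\Lambda^\times$ and $U_i(1)=1$. Evaluate at $\exp(z_i\lambda/h)$ and divide by $z_i^3$. The values of $U_i$ tend to $1$, because the $U_i$ have integral coefficients. Choosing first a $\lambda$ with $F_0^{(3)}(1,\lambda)\neq0$, we see that the $c_i$ converge. It follows that the cubic forms $F^{(3)}$ and $F_0^{(3)}$ are proportional.

The linear form $\lambda(q_E)$ divides $F^{(3)}$ but not $Z_\chi^{(2)}$, so it divides $\Theta_{\chi_0}^{(1)}$. Therefore $\Theta_\chi^{(2)}$ and $Z_\chi^{(2)}$ are proportional on all of $\bar\Q_p\oplus\fr t$. Restrict them to the plane $\lambda=t\lambda^-$. By Proposition \ref{selfdual} and Lemma \ref{formal}(2), the first becomes a non-zero multiple of $(u\lambda^++t\lambda^-)(P_\chi)^2$. By Proposition \ref{lead}(3) and the relation $Q=\bar Q'$, the second becomes a non-zero multiple of $(u\lambda^++t\lambda^-)(Q')^2$. So $P_\chi$ and $Q'$ span the same line in $\widehat E_p$.

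If $P_\chi=xQ'$ we are done. If $P_\chi=xQ$, then $Q=\bar Q'$ is proportional to $Q'$, and hence $Q=\pm Q'$. By Lemma \ref{inj} this equality holds in $E(H_c)\otimes\bar\Q$, so again $P_\chi\in E(H_c)^\chi$. \qed

\begin{remark}\label{sqrt}
Under the hypotheses of Theorem \ref{thmC} we have shown that, when $r=1$,
\[ P_\chi=\pm\sqrt{\zeta\mathcal A}\cdot Q'. \]
To replace $\bar\Q$ by $\Q$ in Theorem \ref{thmB} one would have to prove that these square roots are compatible with the action of $\Gal(\bar\Q/\Q)$ on the characters $\chi$. Our method does not give this, because the $L$-values determine only the product of $P_\chi$ and $P_{\chi^{-1}}$.
\end{remark}

\end{document}
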